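# Discretely self-similar blow-up for a nonlinear wave equation above the conformal exponent

Claude

*Autonomous unpublished manuscript*

> We prove that blow-up at the ODE rate for the focusing semilinear wave equation need not be asymptotically self-similar when the exponent is larger than the conformal one. In every dimension $d\ge2$, and for exponents arbitrarily close to the conformal exponent, there are radial solutions which are periodic and not stationary in similarity variables. In dimension two, there are rotating solutions of this kind for a dense set of exponents in $(5,9)$. The argument has three parts. The backward light cone of the singularity is first turned into a null infinity by a conformal rescaling, and the Goursat problem is solved there. Estimates on highly excited self-similar solutions then show that the loss through null infinity can exactly compensate the gain due to the lack of conformal invariance. Lastly, periodic solutions are obtained by a Hopf bifurcation.

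## Introduction

The singularities of real solutions of the focusing wave equation
$$\partial_t^2u-\Delta u=|u|^{p-1}u,\qquad x\in\mathbb R^d,\tag{0.1}$$
are usually described in similarity variables. If the singular point is the origin, one writes
$$u(t,x)=|t|^{-\frac2{p-1}}f(s,y),\qquad s=-\log|t|,\quad y=x/|t|,\quad t<0 .$$
Self-similar solutions are those for which $f$ does not depend on $s$. Below the conformal exponent $p_c=1+4/(d-1)$, Antonini and Merle ([2]) found a functional which decreases strictly along non-stationary solutions on $|y|<1$. Merle and Zaag used it to obtain the blow-up rate at non-characteristic points for $p\le p_c$ ([19]) and, in dimension one, the convergence of $f$ ([20]). We refer to [27] for a survey.

No such functional is known for $p>p_c$. In that range there are upper bounds on the rate (Killip–Stovall–Visan [17], Hamza–Zaag [11] and, under a hypothesis on the profile, Kaabi [15]) and stability results for the ODE solution (Donninger–Schörkhuber [8]). The singularities observed numerically by Bizoń, Chmaj and Tabor ([5]) are asymptotically self-similar, and this is the expected behaviour (see [9, §1.1]). To our knowledge, it has remained open, even for radial solutions, whether blow-up at the ODE rate must be asymptotically self-similar.

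The simplest alternative is discrete self-similarity, that is, periodicity of $f$ in $s$. It was discovered in gravitational collapse by Choptuik ([6], see also [22]). It has also been produced in wave equations designed for that purpose, such as Tao's systems ([25]) and the models with derivative nonlinearities of [24].

We show here that it occurs for (0.1) itself, which answers the question negatively (Theorem 4.3). Radial examples exist in all dimensions $d\ge 2$, for exponents arbitrarily close to $p_c$. Hence the range in which a strict Lyapunov functional exists cannot be enlarged to any interval $(1,p_c+\varepsilon)$. For $d=2$, examples exist for a dense set of exponents in $(5,9)$.

The geometric viewpoint is that of conformal scattering, as developed by Friedlander ([10]), Baez–Segal–Zhou ([3]) and, for a cubic equation with a variable coefficient, Joudioux ([14]). After a conformal rescaling, an asymptotic condition becomes a Goursat problem at null infinity, and the flux of the trace is balanced against the terms which break conformal invariance. We apply a conformal rescaling to the backward cone of a singularity, whose interior is conformal to $\mathbb R\times\mathbb H^d$ (see [4, 26]). The failure of conformal invariance appears there as a uniform amplification, and the flux through the cone as a damping.

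The main difficulty is to find oscillations whose damping is small enough to be compensated. They are carried by highly excited radial self-similar solutions, whose existence goes back to [4, 16, 18]. The threshold effect behind Section 3.2 is related to the oscillation theory of perturbed periodic operators of Rofe-Beketov and Schmidt ([23]). The bifurcation argument is a version of the topological Hopf theorem of [1, 7, 13], for which we include a proof.

The plan is the following:

- Section 1 describes the conformal geometry, the Goursat problem and the retarded operator.
- Section 2 contains the a priori estimates on excited profiles, near the axis, near null infinity, and in between.
- Section 3 proves that non-real eigenvalues cross the imaginary axis as $p$ varies.
- Section 4 constructs the periodic solutions.
- The appendix contains a high frequency estimate and a topological lemma.

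## Conventions and notations

Let $d\geq 2$ and set
$$h=\frac{d-1}2,\qquad a=\frac2{p-1},\qquad \alpha=h-a,\qquad \kappa=\frac{2h}{2a+1},\qquad N(u)=|u|^{p-1}u .$$
We fix $\bar p$ with $p_c<\bar p<1+4d/(d-1)^2$ and assume $p\in[p_c,\bar p]$. Then
$$0\le\alpha<\frac{d-1}{2d},\qquad 0<\kappa<1,$$
the equation is energy-subcritical, and $\alpha=0$ only for $p=p_c$. When $d=2$, this means $5\le p<9$, $\alpha<1/4$ and $\kappa<2/3$.

- $B_R$ is the ball $\{|y|<R\}$, and $\mathcal C_R=\{t<0,\ |x|<R|t|\}$. For $R\ge1$, this cone contains the causal past of each of its points.
- $Z_k=[k,k+1]\times B_R$. The subscript "ul" denotes the supremum over $k\in\mathbb Z$ of a norm on $Z_k$.
- $m\ge0$ is an integer, equal to $0$ unless $d=2$. When $d=2$, $\varphi$ is the polar angle.
- $A\lesssim B$ means $A\le CB$, and $A\approx B$ means $A\lesssim B\lesssim A$. Zeros of holomorphic functions are counted with multiplicity.

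## 1. Geometric and functional preliminaries

### 1.1. Geometric framework

In $\mathcal C_1$, put $t=-e^{-\tau}\cosh\rho$ and $|x|=e^{-\tau}\sinh\rho$, so that $|y|=\tanh\rho$ and $s=\tau-\log\cosh\rho$. The Minkowski metric is $e^{-2\tau}(d\tau^2-g_{\mathbb H^d})$, and the light cone becomes the future null infinity of $\mathbb R\times\mathbb H^d$. The function $w=e^{-a\tau}u=(\cosh\rho)^{-a}f$ satisfies
$$(\partial_\tau-\alpha)^2w-(\Delta_{\mathbb H^d}+h^2)w=N(w).\tag{1.1}$$
Radial self-similar solutions are given by
$$w''+2h\coth\rho\,w'+(h^2-\alpha^2)w+N(w)=0 .\tag{1.2}$$
Their linear perturbations $e^{\lambda\tau+im\varphi}\psi(\rho)$ satisfy, with $z=\lambda-\alpha$,
$$\psi''+2h\coth\rho\,\psi'+\Big(h^2-z^2-\frac{m^2}{\sinh^2\rho}+p|w|^{p-1}\Big)\psi=0 .\tag{1.3}$$

### 1.2. Goursat problem at null infinity

Let $X=e^{-2\rho}=(1-|y|)/(1+|y|)$, and write $w=e^{-a\rho}G_0(X)$ and $\psi=e^{-(h+z)\rho}G(X)$. Up to powers of $(1+X)/2$, the functions $G_0$ and $G$ are the corresponding unknowns in similarity variables. Equation (1.3) becomes
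$$XG''+(1+z)G'=\frac{h}{1-X}\big(2XG'+(h+z)G\big)+\Big(\frac{m^2}{(1-X)^2}-\frac p4|G_0|^{p-1}\Big)G .\tag{1.4}$$
The function $G_0$ satisfies the same equation with $z=-\alpha$, $m=0$, and $\frac14$ in place of $\frac p4$. These equations remain valid for $X<0$, that is, outside the cone.

**Lemma 1.1.** *Let $b_\pm\neq0$.*

1. *Equation (1.2) has a unique solution $w^-$, analytic in $\rho^2$ near $0$, with $w^-(0)=b_-$. It has a unique solution $w^+$ for which $G_0$ is analytic near $0$ and $G_0(0)=b_+$. Both are defined on $(0,\infty)$ and have simple zeros.*
2. *For $w=w^-$, equation (1.3) has a solution $\psi^-=\rho^m(1+O(\rho^2))$. For $w=w^+$, it has a solution $\psi^+$ for which $G$ is analytic and $G(0)=1/\Gamma(1+z)$. Both are entire in $z$.*
3. *At any point where $w^\pm\ne0$, these functions and their first derivatives are analytic in $(p,b_\pm,z)$.*

*Proof.* All four equations have the form $XG''+(1+\zeta)G'=H(X,G,XG')$ with $H$ analytic; at the axis one takes $X=\rho^2$. For $\operatorname{Re}\zeta>-1$, this is equivalent to
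$$G'(X)=\int_0^1\mu^\zeta H\big(\mu X,G(\mu X),\mu XG'(\mu X)\big)\,d\mu .$$
This defines a contraction on bounded holomorphic functions in a small disc, depending analytically on the parameters. In the linear case, the Frobenius series extends the solution to all $z$, with at most simple poles at the negative integers. These are removed by $1/\Gamma(1+z)$.

The energy $\frac12w'^2+\frac12(h^2-\alpha^2)w^2+\frac1{p+1}|w|^{p+1}$ has derivative $-2h\coth\rho\,w'^2$, so the solutions are global. Their zeros are simple by uniqueness.

Analytic dependence is clear as long as $w\neq0$. To pass a zero, take $w$ as the independent variable between two small levels of opposite signs. The resulting system for $(\rho,w',\psi,\psi')$ is continuous in $w$ and analytic in the unknowns and the parameters. Its flow is therefore analytic. ∎

**Definition 1.2.** A *profile* is a solution of (1.2) of the form $w=w^-=w^+$. Its *Jost functions* are the constants
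$$J_m(z)=\sinh^{2h}\rho\,\big(\psi^-\partial_\rho\psi^+-\psi^+\partial_\rho\psi^-\big).$$
The *critical line* is the line $\operatorname{Re}z=-\alpha$.

Note that $J_m(\bar z)=\overline{J_m(z)}$.

**Lemma 1.3.** *The zeros of $J_m$ in $\operatorname{Re}z\ge0$ are real and satisfy $z^2\le\sup p|w|^{p-1}$.*

*Proof.* The flux $F=\sinh^{2h}\rho\,\operatorname{Im}(\overline{\psi^+}\partial_\rho\psi^+)$ satisfies
$$F'=\operatorname{Im}(z^2)\sinh^{2h}\rho\,|\psi^+|^2,\qquad F=-4^{-h}e^{-2\rho\operatorname{Re}z}\big(|G(0)|^2\operatorname{Im}z+o(1)\big)\quad(\rho\to\infty).$$
At a zero of $J_m$ we have $F(0)=0$, and this forces $\operatorname{Im}z=0$. If $z>0$, then $\psi^+$ is square integrable, and the bound follows from $-\Delta_{\mathbb H^d}\ge h^2$. ∎

**Remark.** The trace at null infinity damps every oscillating mode, at the rate $-\operatorname{Re}z$. The shift $\lambda=z+\alpha$ amplifies all modes at the rate $\alpha$. The two effects cancel on the critical line.

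### 1.3. The retarded operator

Let $\mathcal R$ be the retarded solution operator of $\Box=\partial_t^2-\Delta$. Besides the energy inequality, we use two known estimates.

- Strichartz's estimate: $\mathcal R$ maps $L^{2(d+1)/(d+3)}(\mathbb R^{1+d})$ into $C_t\dot H^{1/2}_x$.
- The estimate of Harmse and Oberlin ([12, 21]): $\mathcal R$ maps $L^{r_0}(\mathbb R^{1+d})$ into $L^{q_0}(\mathbb R^{1+d})$ when
$$\frac1{r_0}-\frac1{q_0}=\frac2{d+1},\qquad r_0<\frac{2d}{d+1},\qquad q_0>\frac{2d}{d-1}.$$

Fix $R>1$. For $g$ defined on $\mathbb R\times B_R$, define $\mathcal K_ag$ by
$$|t|^{-a}(\mathcal K_ag)(s,y)=\mathcal R\big[|t|^{-a-2}g\big]\quad\text{in }\mathcal C_R .$$

**Lemma 1.4.** *There are $c\in(\alpha(\bar p),\frac12)$, $\varsigma>0$, and exponents $\frac{2(d+1)}{d+3}<r<2<q$, with $q>\bar pr$ and $q>\frac{(d+1)(\bar p-1)}2$, such that the following holds. If $g$ is supported in $Z_j$, then $\mathcal K_hg=0$ for $s<j$ and, for $k\ge j$,*
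$$\|\mathcal K_hg\|_{W^{\varsigma,q}(Z_k)}\lesssim e^{-c(k-j)}\|g\|_{L^r},\qquad\|\mathcal K_hg\|_{H^1(Z_k)}\lesssim e^{-c(k-j)}\|g\|_{L^2}.$$

*Proof.* We may take $j=0$. Choose $q_0$ with
$$\frac{(d+1)(\bar p-1)}2<q_0<\frac{2d(d+1)}{(d-1)^2},$$
and let $c=h-(d+1)/q_0$. The corresponding pair $(r_0,q_0)$ is admissible, and $q_0>\bar pr_0$. A change of variables gives
$$\|\mathcal K_hg\|_{L^{q_0}(Z_k)}\lesssim e^{-ck}\|g\|_{L^{r_0}} .$$
In the same way, the energy inequality bounds $\nabla_y\mathcal K_hg$ and $(\partial_s+y\cdot\nabla_y+h)\mathcal K_hg$ in $L^2(Z_k)$ by $Ce^{-k/2}\|g\|_{L^2}$. Together, these bounds prove the second estimate. The first follows by interpolation, with $(r,q)$ close to $(r_0,q_0)$. ∎

Since $\mathcal K_a=e^{\alpha s}\mathcal K_he^{-\alpha s}$, summation over $j$ defines $\mathcal K_a$ as a bounded operator from $L^r_{\rm ul}$ into $W^{\varsigma,q}_{\rm ul}$.

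For $|\operatorname{Re}z|<c$, define $K(z)$ by $\mathcal K_h(e^{zs}g(y))=e^{zs}K(z)g$. This operator is holomorphic in $z$, compact from $L^r(B_R)$ to $L^q(B_R)$, and bounded from $L^2$ to $H^1$. Moreover
$$\mathcal K_a(e^{\lambda s}g)=e^{\lambda s}K(\lambda-\alpha)g,\qquad |z|\,\|K(z)\|_{L^2\to L^2}\lesssim1\quad(-\alpha\le \operatorname{Re}z\le0).\tag{1.5}$$

Let $f_p(|y|)$ be a profile, written in similarity variables. Take $R>1$ so close to $1$ that $f_p$ extends analytically, without zeros, to $1\le|y|\le R$. Put $\mathcal V_p=p|f_p|^{p-1}$.

**Proposition 1.5.** *We have $f_p=\mathcal K_aN(f_p)$. Let $|\operatorname{Re}z|<c$, and consider $I-K(z)\mathcal V_p$ on the functions $e^{im\varphi}g(|y|)$ of $L^q(B_R)$.*

1. *It is invertible if and only if $J_m(z)\neq0$.*
2. *At a zero of $J_m$, its kernel is spanned by one function, which is not identically zero in $B_1$. Its inverse has a pole whose order is the order of the zero.*
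3. *The zeros of $J_m$ in $\operatorname{Re}z\ge-\alpha$ satisfy $|z|\lesssim1+\|\mathcal V_p\|_\infty$, uniformly in $m$.*

*Proof.* Define $L(z)$ by $\Box(|t|^{-h-z}g(y))=|t|^{-h-z-2}L(z)g$. Then $K(z)$ is a right inverse of $L(z)$.

The operator $L(z)$ is injective on $H^1(B_R)$. Indeed, if $L(z)g=0$, the energy of the free wave $|t|^{-h-z}g$ in the sections of $\mathcal C_R$ is non-increasing in $t$. It is also a multiple of $|t|^{-1-2\operatorname{Re}z}$, so it vanishes. The wave is then constant, and thus zero, because $h+z\ne0$.

This gives $f_p=\mathcal K_aN(f_p)$. It also shows that $g=K(z)(\mathcal V_pg+k)$ if and only if $g\in H^1$ and $(L(z)-\mathcal V_p)g=k$.

For $k=0$, the last equation is (1.3). A solution which is $H^1$ near the axis is a multiple of $\psi^-$. On either side of the cone, a solution of (1.4) which is not analytic contains a term $|X|^{-z}$, or $\log|X|$ if $z=0$, and is not $H^1$. An $H^1$ solution is continuous across the cone, so it is the same multiple of $\psi^+$ on both sides. This identifies the kernel, and the Fredholm alternative gives point 1.

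The operator $K_{\mathcal V}=(I-K\mathcal V_p)^{-1}K$ has poles of the same order as $(I-K\mathcal V_p)^{-1}=I+K_{\mathcal V}\mathcal V_p$. Let $k$ be smooth and supported away from the axis and the cone. Inside the cone, $K_{\mathcal V}k$ is given by the Green function $\psi^-(\rho_<)\psi^+(\rho_>)/J_m$. Outside, it is continued by solving the differential equation. Hence $J_mK_{\mathcal V}k$ is holomorphic, and for a suitable $k$ it does not vanish at the given zero. Such $k$ are dense, which proves point 2.

Point 3 follows from (1.5) and Lemma 1.3. ∎

## 2. A priori estimates

This section describes the profiles with many zeros. We take $m=0$ and use the Liouville variables
$$\xi=\int_0^\rho(\sinh\rho')^{-\kappa}d\rho'\in(0,\xi_*),\qquad v=(\sinh\rho)^{a\kappa}w,\qquad\chi=(\sinh\rho)^{a\kappa}\psi .$$
The interval $(0,\xi_*)$ is bounded. We cut it at its midpoint into an inner half, labelled $-$, and an outer half, labelled $+$. **On each half, the independent variable is the distance $\delta$ to the endpoint, and a prime denotes $d/d\delta$.**

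Equations (1.2) and (1.3) become
$$v''+N(v)+Qv=0,\qquad\chi''+\big(p|v|^{p-1}+Q+\gamma S\big)\chi=0,\tag{2.1}$$
where
$$\gamma=\alpha^2-z^2,\qquad S=\sinh^{2\kappa}\rho,\qquad Q=S\Big(\frac{\kappa^2}4-\alpha^2+\frac{a\kappa(a\kappa+1-2h)}{\sinh^2\rho}\Big).$$
Since $\delta\approx\rho^{1-\kappa}$ on the inner half and $\delta\approx e^{-\kappa\rho}$ on the outer half,
$$|Q|+S+\delta|Q'|+\delta|S'|\lesssim\delta^{-2}.\tag{2.2}$$
Furthermore, $\delta^2Q$ has a limit at each end, $\delta^2S$ tends to $0$ at the axis, and $\delta^2S\approx1$ on the outer half.

The local frequency $\omega>0$ of a non-zero solution is defined by
$$\omega^{2a+2}=\tfrac12v'^2+\tfrac1{p+1}|v|^{p+1}.$$
Thus $|v|\lesssim\omega^a$ and $|v'|\lesssim\omega^{a+1}$. The derivative of the right-hand side is $-Qvv'$, so that
$$|\omega'|\lesssim\delta^{-2}.\tag{2.3}$$

### 2.1. Estimates near the axis and near null infinity

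Put $\epsilon_-=|b_-|^{-(1-\kappa)/a}$ and $\epsilon_+=|b_+|^{-\kappa/a}$. Since the equation is odd, we may suppose $b_\pm>0$ in the next two lemmas.

**Lemma 2.1.** *As $\epsilon=\epsilon_\pm\to0$, the following limits hold in $C^2_{\rm loc}(0,\infty)$, uniformly in $p$.*

1. *The function $\epsilon^av^\pm(\epsilon\,\cdot)$ tends to a non-zero solution $v_0$ of $v_0''+N(v_0)+Q_0\delta^{-2}v_0=0$, where $Q_0$ is a constant. For this solution, $\delta\omega$ is unbounded as $\delta\to\infty$.*
2. *After multiplication by a factor $\epsilon^{k+k'z}$, the function $\chi^\pm(\epsilon\,\cdot)$ tends to a non-zero limit $\chi_0$, locally uniformly in $\operatorname{Re}z>-1$. Here $k,k'$ are real, and $k'=0$ at the axis.*
3. *The limits are continuous in $(p,z)$. For $z=-\alpha$, $\chi_0$ is a multiple of $av_0+\delta v_0'$.*

*Proof.* In the proof of Lemma 1.1, divide the nonlinear unknown by $b=b_\pm$ and use $b^{p-1}X$ as the variable. The equations then depend analytically on $b^{1-p}$, the value $0$ included.

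At the axis, $b^{-1}w^-(b^{-1/a}\,\cdot)$ therefore tends to the regular radial solution of $\Delta w+N(w)=0$ in $\mathbb R^d$. At null infinity, put $\ell=a^{-1}\log |b_+|$. Then $w^+(\ell+\sigma)$ tends to the solution $W(\sigma)\sim e^{-a\sigma}$ of
$$W_{\sigma\sigma}+2hW_\sigma+(h^2-\alpha^2)W+N(W)=0\tag{2.4}$$
for which $e^{a\sigma}W$ is analytic in $e^{-2\sigma}$. The linear solutions converge in the same way. These are the stated limits.

The two limit equations are invariant under scaling and under translation, respectively. The generator of the symmetry gives a solution of the linearized equation with $z=-\alpha$, in the required analytic class. In Liouville variables it is a multiple of $av_0+\delta v_0'$.

It remains to prove that $\delta\omega$ is unbounded. As a function of $\log\delta$, the quantity $\tilde v=\delta^av_0$ satisfies
$$\ddot{\tilde v}-(2a+1)\dot{\tilde v}+k_0\tilde v+N(\tilde v)=0,\qquad k_0=a(a+1)+Q_0 .$$
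Also $(\tilde v,\dot{\tilde v})\to0$ at $-\infty$, since $v_0$ behaves like a positive power of $\delta$. The energy
$$\tfrac12\dot{\tilde v}^2+\tfrac{k_0}2\tilde v^2+\tfrac1{p+1}|\tilde v|^{p+1}$$
is therefore increasing and positive. If the orbit were bounded, it would accumulate at an equilibrium of positive energy. All equilibria have non-positive energy, so the orbit is unbounded, and so is $\delta\omega$. ∎

### 2.2. Estimates in the intermediate region

**Lemma 2.2.** *For every large $K_0$, there is $L$ such that the following holds for small $\epsilon_\pm$, uniformly in $p$. On $I_\pm=[L\epsilon_\pm,\xi_*/2]$, the solution $v^\pm$ satisfies*
$$\delta\omega\ge K_0,\qquad \omega\approx\epsilon_\pm^{-1}.$$
*Its number of zeros in the corresponding half is $\approx\epsilon_\pm^{-1}$.*

*Proof.* By (2.3), $|\omega(\delta)-\omega(\delta_0)|\le C/\delta_0$ for $\delta\ge\delta_0$, and the same is true for $v_0$. Once $\delta\omega$ is large, $\omega$ is thus almost constant. By Lemma 2.1 and compactness in $p$, we can choose $L$ so that $\delta\omega\ge3K_0$ at $\delta=L$ for $v_0$. The first two claims follow.

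On $I_\pm$, after rescaling by $\omega$, the function $v$ solves $v''+N(v)=O(K_0^{-2})v$ with energy close to one. It is therefore $C^1$-close to a periodic solution over a few periods, and consecutive zeros are at distance $\approx\epsilon_\pm$. The number of zeros in $\delta\le L\epsilon_\pm$ is bounded, by the proof of Lemma 2.1. ∎

For a profile, let $n$ be the number of its zeros and let $\Lambda=\omega(\xi_*/2)$. Bounded values of $b_-$, or of $b_+$, give bounded values of $\Lambda$. Hence, if $\Lambda$ is large,
$$n\approx\Lambda\approx\epsilon_-^{-1}\approx\epsilon_+^{-1}.\tag{2.5}$$

The linearized equation oscillates at the frequency $\Lambda$. This oscillation is removed by the unknowns
$$Y_1=\frac{(a+1)v'\chi-av\chi'}\delta,\qquad Y_2=v'\chi'-v''\chi .$$
The map $(\chi,\chi')\mapsto Y=(Y_1,Y_2)$ has determinant $D/\delta$, where
$$D=(a+1)v'^2-avv''=(2a+2)\omega^{2a+2}+aQv^2\approx\omega^{2a+2}\quad\text{on }I_\pm .$$
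When one passes from one half to the other, $Y_1$ changes sign and $Y_2$ does not.

**Lemma 2.3.** *On $I_\pm$, with constants independent of $K_0$,*
$$\delta Y'=\begin{pmatrix}-1&1\\-\gamma M&0\end{pmatrix}Y+O\Big(\frac{1+|\gamma|}{\delta\omega}\Big)Y,\qquad M=\frac{\delta^2Sv'^2}D\lesssim\delta^2S .\tag{2.6}$$
*There is $c_*>0$ with the following property. For real $\gamma$ and real solutions, the sector $\frac12\le Y_1/Y_2\le2$ is invariant for increasing $\delta$ wherever*
$$|\gamma|M+\frac{1+|\gamma|}{\delta\omega}\le c_* .\tag{2.7}$$

*Proof.* Using (2.1) and $ap=a+2$, we find
$$D\chi=\delta v'Y_1+avY_2,\qquad(\delta Y_1)'=Y_2+(a\gamma S-2Q)v\chi,\qquad Y_2'=(Q'v-\gamma Sv')\chi .$$
Together with (2.2), these identities give (2.6). In the sector, the ratio $\zeta=Y_1/Y_2$ satisfies $\delta\zeta'=1-\zeta+O(c_*)$, which proves the invariance. ∎

We now fix $K_0$ and $\gamma_0>0$ such that (2.7) holds on $I_\pm$ whenever $|\gamma|\le\gamma_0$.

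### 2.3. Branches of profiles

**Proposition 2.4.** *There are $\Lambda_0$ and $p'>p_c$ such that every profile with $\Lambda\ge\Lambda_0$ satisfies $J_0(-\alpha)\neq0$, and also $J_0(0)\ne0$ if $p\le p'$.*

*Proof.* For $v=v_0$ and $\chi=av_0+\delta v_0'$, a direct computation gives $Y_1=Y_2=D$. By Lemma 2.1, the vector $Y$ associated with $\chi^\pm$ therefore lies in the sector at $\delta=L\epsilon_\pm$ when $z=-\alpha$. By continuity, the same is true for $z=0$ if $p$ is close to $p_c$.

By Lemma 2.3, both vectors remain in the sector up to the midpoint. When they are expressed in the same variable there, their ratios $Y_1/Y_2$ have opposite signs. Hence $\chi^-$ and $\chi^+$ are independent. ∎

**Proposition 2.5.** *For arbitrarily large $n$, there is a family $(f_p)_{p\in[p_c,\bar p]}$ of profiles with $n$ zeros and $\Lambda\ge\Lambda_0$, for which $b_\pm(p)$ and $J_m(z,p)$ are analytic.*

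*Proof.* First let $p=p_c$. The function $\phi=\sinh^h\rho\,w^-$ solves
$$\phi_{\rho\rho}=\frac{h(h-1)\phi-N(\phi)}{\sinh^2\rho}.$$
For $\rho\geq1$, the quantity $E=1+\frac12\phi_\rho^2+|\phi|^{p+1}/((p+1)\sinh^2\rho)$ satisfies $E_\rho\le Ce^{-\rho}E$. It follows that $\phi=O(\rho)$, and then that $\phi=c_1\rho+c_0+o(1)$, locally uniformly in $b_-$.

Where $c_1\ne0$, the number of zeros of $w^-$ is finite and locally constant in $b_-$. This number tends to infinity with $b_-$, by Lemma 2.2. Hence $c_1$ vanishes for arbitrarily large values of $b_-$. For such a value, $\phi$ is the unique bounded solution of the Volterra equation with limit $c_0$ at infinity. Thus $c_0\neq0$, and $w^-=w^+$ with $b_+=2^hc_0$.

Now match the Cauchy data of $w^-$ and $w^+$ at a point where they do not vanish. The Jacobian with respect to $(b_-,b_+)$ is a non-zero multiple of $J_0(-\alpha)$. By Proposition 2.4 and the implicit function theorem, the profile continues analytically in $p$.

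Along the branch, $n$ is constant. If $n$ is large, (2.5) keeps $\Lambda$ above $2\Lambda_0$ and keeps $b_\pm$ in a compact subset of $\mathbb R\setminus\{0\}$. The branch therefore extends to $[p_c,\bar p]$. ∎

These families will be called *branches*.

## 3. Crossing of the critical line

### 3.1. Counting crossings

Let $H(\lambda,t)$ be holomorphic in $\lambda$, not identically zero for any $t$, and continuous in a real parameter $t$. Suppose that $H(i\nu_*,t_*)=0$, and that $H(\cdot,t)$ has no imaginary zero near $i\nu_*$ for $t\ne t_*$ close to $t_*$. The *crossing number* at $(t_*,\nu_*)$ is the jump, as $t$ passes $t_*$, of the number of zeros near $i\nu_*$ with positive real part.

**Lemma 3.1.** *Up to a universal sign, the crossing number is the winding number of $(t,\nu)\mapsto H(i\nu,t)$ around a small rectangle centred at $(t_*,\nu_*)$.*

*Proof.* Consider the box
$$0\le\operatorname{Re}\lambda\le\varepsilon,\qquad |\operatorname{Im}\lambda-\nu_*|\le\varepsilon,\qquad |t-t_*|\le\varepsilon',$$
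with $\varepsilon'$ small in terms of $\varepsilon$. The function $H$ has no zero on the edges, nor on the three lateral faces other than $\operatorname{Re}\lambda=0$. The winding numbers around the six oriented faces add up to zero. It remains to apply the argument principle on the faces $t=t_*\pm\varepsilon'$. ∎

**Lemma 3.2.** *Let $I$ be a compact interval, and let $H$ be analytic near $\mathbb C\times I$, with $H(\bar\lambda,t)=\overline{H(\lambda,t)}$. Assume that its zeros with $\operatorname{Re}\lambda\ge0$ form a bounded set. Let $\beta\geq0$ be a continuous function on $I$ such that:*

- *$H$ has no zero with $\operatorname{Re}\lambda=\beta(t)$;*
- *for at least one $t$, it has no zero with $0\le\operatorname{Re}\lambda\le\beta(t)$.*

*Then $H(\cdot,t)$ has an imaginary zero for only finitely many $t$.*

*Proof.* The set
$$\Sigma=\{(\lambda,t):\ |\operatorname{Re}\lambda|\le\beta(t),\ H(\lambda,t)=H(-\lambda,t)=0\}$$
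is compact, contains the imaginary zeros, and does not meet $|\operatorname{Re}\lambda|=\beta(t)$. Near each of its points, the existence of a common zero is expressed by the vanishing of the resultant of two Weierstrass polynomials.

The projection of $\Sigma$ on $I$ is thus locally the zero set of an analytic function. It is either finite or equal to $I$. The last hypothesis excludes the second case. ∎

**Definition 3.3.** A point $(p_*,\nu_*)\in(p_c,\bar p)\times(0,\infty)$ is a *Hopf point* of a branch, for the mode $m$, if:

1. for every $j\ge1$, $J_{jm}(\cdot,p)$ has no zero on the critical line when $p$ is in a punctured neighbourhood of $p_*$;
2. $J_m(\lambda-\alpha,p)$ has a non-zero crossing number at $(p_*,\nu_*)$.

### 3.2. Radial modes

**Proposition 3.4.** *Fix $p>p_c$ with $\alpha^2<\gamma_0$. If $\Lambda$ is large enough, $J_0$ has a zero in the strip $-\alpha<\operatorname{Re}z<0$.*

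*Proof.* Fix $0<\nu_1<\nu_2$ with $\alpha^2+\nu_2^2\le\gamma_0$, and a large number $\nu_3$, chosen below. Let
$$\Omega=\{|\operatorname{Re}z|<\alpha,\ \nu_1/2<\operatorname{Im}z<2\nu_3\}.$$
By Lemma 1.3, it is enough to find a zero in $\Omega$. Suppose that there is none, for a sequence of profiles with $\Lambda\to\infty$.

*Step 1: a normal family.* Using Lemma 2.1, normalize $\chi^\pm$ so that their vectors $Y$ at $\delta=L\epsilon_\pm$ converge. Let $Y^-(z)$ and $Y^+(z)$ be the vectors of $\chi^-$ and $\chi^+$ at the point $L\epsilon_+$ of the outer half. Then $\tilde J=\det(Y^-,Y^+)$ is the product of $J_0$ by a holomorphic function without zeros.

The intervals $I_\pm$ have length $O(\log\Lambda)$ for the measure $d\delta/\delta$. Gronwall's lemma applied to (2.6) gives
$$\Lambda^{-C}\le|Y^-|\le\Lambda^C\quad\text{on }\Omega .$$
For $z=i\nu$, the vector $Y^-$ is real. The real and imaginary parts of $\lim Y^+$ are independent, because the flux of Lemma 1.3 is a non-zero constant for the limit equation as well. Hence $|\tilde J|\le\Lambda^C$ on $\Omega$, and $|\tilde J(i\nu_1)|\ge\Lambda^{-C}$. The functions
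$$\Phi(z)=\frac1{\log\Lambda}\log\frac{\tilde J(z)}{\tilde J(i\nu_1)}$$
vanish at $i\nu_1$ and have real part bounded above. A subsequence converges to a holomorphic function $\Phi_\infty$ on $\Omega$.

*Step 2: the phase.* For $\nu\in[\nu_1,\nu_3]$, the real-linear maps $Y\mapsto\det(Y,Y^+(i\nu))$ from $\mathbb R^2$ to $\mathbb C$ converge uniformly to invertible maps. Up to a sign and a bounded error, the variation of $\arg\tilde J(i\nu)$ is therefore the variation of the polar angle of $Y^-(i\nu)$.

Let $\Theta_\pm(\nu)$ be the angle through which the vector of $\chi^-$ turns over $I_\pm$, and let $\Theta=\Theta_-+\Theta_+$. The initial vector at $L\epsilon_-$ converges, so
$$|\operatorname{Im}\Phi(i\nu)|\log\Lambda=|\Theta(\nu)-\Theta(\nu_1)|+O(1).\tag{3.1}$$

Two non-zero solutions of a real planar linear system turn through angles which differ by less than $\pi$. The invariant sector therefore gives $\Theta_\pm(\nu)=O(1)$ for $\nu\le\nu_2$. It also gives $\Theta_-(\nu_3)=O(1)$. Indeed, $M$ tends to $0$ at the axis, so (2.7) holds on $I_-$ outside two intervals of bounded logarithmic length.

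*Step 3: rotation on the outer half.* We have
$$(2a+1)v'^2=D+a(vv')',\qquad |D'|\lesssim D/\delta .$$
Put $\bar M=\delta^2S/(2a+1)$. An integration by parts shows that, on any subinterval of a dyadic interval $[\delta_0,2\delta_0]\subset I_+$,
$$\int(M-\bar M)\,\frac{d\delta}\delta=O\Big(\frac1{\delta_0\Lambda}\Big).$$
Integrating by parts once more in Duhamel's formula, we see that the fundamental matrix of (2.6) on this dyadic interval is within $O(1/(\delta_0\Lambda))$ of that of the system with $\bar M$ in place of $M$ and no remainder.

In that system, $\vartheta=\delta Y_1$ satisfies
$$\vartheta'=Y_2,\qquad \vartheta''+(\alpha^2+\nu^2)\bar M\delta^{-2}\vartheta=0 .$$
Since $\bar M\approx1$, we can fix $\nu_3$ so that, for $\nu=\nu_3$, every solution has four zeros in every dyadic interval. The true solution then turns by at least $2\pi$, always in the same direction, on all but a bounded number of dyadic intervals. Therefore $|\Theta_+(\nu_3)|\gtrsim\log\Lambda$.

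By (3.1), the real-analytic function $\nu\mapsto\operatorname{Im}\Phi_\infty(i\nu)$ vanishes on $[\nu_1,\nu_2]$ but not at $\nu_3$. This is a contradiction. ∎

**Proposition 3.5.** *For every $\varepsilon>0$, some branch has a Hopf point for the mode $0$ with $p_*<p_c+\varepsilon$.*

*Proof.* Fix $p_1\in(p_c,p_c+\varepsilon)$ with $p_1\le \min(p',\bar p)$ and $\alpha(p_1)^2<\gamma_0$. Take a branch with $n$ so large that Proposition 3.4 applies at $p_1$.

On $I=[p_c,p_1]$, the function $H(\lambda,p)=J_0(\lambda-\alpha,p)$ has no zero on $\operatorname{Re}\lambda=\alpha$ and none at $\lambda=0$, by Lemma 1.3 and Proposition 2.4. Its zeros with $\operatorname{Re}\lambda\ge0$ are bounded, by Proposition 1.5. Lemma 3.2 applies with $\beta=\alpha$, its last hypothesis being satisfied at $p_c$. Imaginary zeros thus occur for only finitely many $p$.

The number of zeros in $0<\operatorname{Re}\lambda<\alpha$ is $0$ near $p_c$ and positive near $p_1$. It can change only through imaginary zeros, so one of these has a non-zero crossing number. This zero is not $\lambda=0$, and by conjugation we may take $\nu_*>0$. ∎

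### 3.3. Rotating modes in dimension two

Let $d=2$ and $m\geq1$. The function $\phi=(\sinh\rho)^{1/2}\psi$ satisfies
$$\phi_{\rho\rho}=(z^2+U)\phi,\qquad U=T-V,\qquad T=\frac{m^2-\frac14}{\sinh^2\rho},\qquad V=p|w|^{p-1}.\tag{3.2}$$
Recall that $\ell=a^{-1}\log|b_+|$, and put
$$\sigma=\rho-\ell,\qquad \eta=2me^{-\ell}.$$
When $n\to\infty$ and $(p,\eta)$ converges, $U$ tends locally uniformly to
$$U_\eta(\sigma)=\eta^2e^{-2\sigma}-p|W(\sigma)|^{p-1}.$$

By (2.5), $(T/\eta^2)^{\kappa/2}\approx\Lambda\sinh^{-\kappa}\rho$, which is the local frequency in the variable $\rho$. Since $V=p\sinh^{-2\kappa}\rho\,|v|^{p-1}$, Lemma 2.2 and the limits at the two ends give, for $i=0,1,2$,
$$|\partial_\rho^iV|\lesssim(T/\eta^2)^{(2+i)\kappa/2}\ \text{ if }T\ge\eta^2,\qquad|\partial_\rho^iV|\lesssim T/\eta^2\ \text{ if }T\le\eta^2 .\tag{3.3}$$
These bounds pass to the limit problem, in which $T=\eta^2e^{-2\sigma}$.

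For the limit problem, let $\phi^+$ be the solution defined at $+\infty$ as in Lemma 1.1. Let $\phi^-$ be the solution which is bounded at $-\infty$, normalized by $\phi^-(\sigma_0)=1$, where $\sigma_0$ is such that $U_\eta\ge1+|z|^2$ for $\sigma\le\sigma_0$. Their Wronskian $J_\infty(z,\eta)$ is analytic. One value of $\sigma_0$ serves for any compact set of parameters, and its choice does not affect the zeros.

We shall use the following convergence property. For $\operatorname{Re}z>-1$, and after multiplication by a continuous factor without zeros,
$$J_m\longrightarrow J_\infty\quad\text{locally uniformly in }(z,\eta,p).\tag{3.4}$$
To see this, note that the solutions $\phi^+$ converge by their Volterra equation, because $|U|\lesssim e^{-2\sigma}$ for $\sigma\ge0$. Also, $|\phi^-|^2$ is convex to the left of $\sigma_0$ and vanishes on the axis, so the normalized solutions $\phi^-$ are bounded by $1$ there. Any limit is then the unique bounded solution.

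**Lemma 3.6.** *The following holds for $J_m$, uniformly in $p$ and in large $n$, and also for $J_\infty$.*

1. *Given $\eta_0>0$, the zeros with $\operatorname{Re}z\ge-\alpha$ and $\eta\ge\eta_0$ are bounded.*
2. *There is $\eta_1$ such that no zero has $\operatorname{Re}z\ge-\alpha$ when $\eta\ge\eta_1$.*

The proof, which uses $p<9$, is given in Appendix A.1.

**Proposition 3.7.** *Fix $p\in(5,\bar p)$. The function $J_\infty(\lambda-\alpha,\eta)$ has a non-zero crossing number at some point $(\eta_*,\nu_*)$ with $\nu_*>0$.*

*Proof.* Let $\mathcal N(\eta)$ be the number of zeros in $\operatorname{Re}z>-\alpha$. By Lemma 3.6, and Lemma 3.2 with $\beta$ a large constant, $\mathcal N$ is finite, and zeros lie on the critical line only for a discrete set of $\eta\in(0,\infty)$.

For $\eta=0$ and $z=-\alpha$, the solution $\phi^+$ is a multiple of $\phi_0=e^{\sigma/2}W_\sigma$, which has infinitely many zeros. The quadratic form of $-\partial_\sigma^2+U_0$ is negative on the restriction of $\phi_0$ to any bounded nodal interval. By the min-max principle, the number of negative eigenvalues of $-\partial_\sigma^2+U_\eta$ tends to infinity as $\eta\to0$. Each of them gives a zero $z>0$, so $\mathcal N(\eta)\to\infty$.

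We claim that, for small $\eta$, these zeros cannot enter through the real point $z=-\alpha$.

First, $\phi_0$ is not square integrable at $-\infty$. The energy $E$ of (2.4) satisfies $E_\sigma=-W_\sigma^2$. By Lemma 2.2,
$$E\gtrsim|W|^{p+1}\gtrsim e^{-(1+\kappa)\sigma}$$
along a sequence $\sigma\to-\infty$. Along this sequence,
$$\int_\sigma^0\phi_0^2\ge e^\sigma\big(E(\sigma)-E(0)\big)\longrightarrow\infty .$$

Next, fix $\sigma_1\le0$ with $\phi_0(\sigma_1)\ne0$, and let $\mathsf m^\pm=\phi^\pm_\sigma/\phi^\pm$ at $\sigma_1$. The function $\mathsf m^+$ is analytic in $(z,\eta^2)$ near $(-\alpha,0)$, so its derivatives are bounded there. At a real zero, Green's formula gives, with the normalization $\phi^-(\sigma_1)=1$,
$$\partial_z\mathsf m^-=2z\int_{-\infty}^{\sigma_1}(\phi^-)^2,\qquad\partial_{\eta^2}\mathsf m^-=\int_{-\infty}^{\sigma_1}e^{-2\sigma}(\phi^-)^2 .$$
Suppose that $J_\infty(-\alpha,\eta)=0$ with $\eta$ small. Then $\phi^-$ is proportional to $\phi^+$, and hence locally close to $\phi_0/\phi_0(\sigma_1)$. Both integrals are large, so that
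$$\partial_z(\mathsf m^--\mathsf m^+)<0<\partial_{\eta^2}(\mathsf m^--\mathsf m^+).$$
The zero is therefore simple, and it leaves the half-plane $\operatorname{Re}z>-\alpha$ as $\eta$ decreases. This proves the claim.

Since $\mathcal N(\eta)\to\infty$, some non-real zero on the critical line has a non-zero crossing number. ∎

**Proposition 3.8.** *For $d=2$, the exponents of the Hopf points for modes $m\ge1$ are dense in $(5,\bar p)$.*

*Proof.* Fix $p_0\in(5,\bar p)$. By Proposition 3.7 and Lemma 3.1, the function $J_\infty(i\nu-\alpha,\eta)$ for the exponent $p_0$ has a non-zero winding number around a rectangle $[\eta',\eta'']\times[\nu',\nu'']\subset(0,\infty)^2$.

Take a branch with $n$ large. By (2.5), $\ell(p)=(2a+1)\log n+O(1)$. Let $m$ be the integer part of $e^{\ell(p_0)}$. Then
$$\log\eta(p)=2\big(a(p_0)-a(p)\big)\log n+O(1).$$
On the interval $I=\{|p-p_0|\le(\log n)^{-1/2}\}$, the function $\eta(p)$ thus goes from a value tending to $0$ to a value tending to $\infty$.

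At the right end of $I$, Lemma 3.6 shows that no $J_{jm}$ has a zero in $\operatorname{Re}z\ge-\alpha$. Lemma 3.2, with $\beta$ a large constant, gives condition 1 of Definition 3.3 throughout the interior of $I$.

Choose an interval $I'\subset I$ on which $\eta(p)$ goes from $\eta'$ to $\eta''$ without leaving $[\eta',\eta'']$. By (3.4), $J_m(i\nu-\alpha,p)$ has a non-zero winding number around $I'\times[\nu',\nu'']$ when $n$ is large. Its zeros in this rectangle are finite in number. By Lemma 3.1, one of them has a non-zero crossing number. Finally, $I$ shrinks to $p_0$ as $n\to\infty$. ∎

## 4. Construction of the discretely self-similar solutions

### 4.1. Bifurcation and regularity

**Proposition 4.1.** *Let $(p_*,\nu_*)$ be a Hopf point for the mode $m$. There is $R>1$ such that, for some exponents $p$ arbitrarily close (possibly equal) to $p_*$, the equation $f=\mathcal K_aN(f)$ has a real solution in $L^q_{\rm ul}(\mathbb R\times B_R)$ of the form*
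$$f=f_p(|y|)+g(\nu s+m\varphi,|y|),\qquad\nu>0 .$$
*Here $g$ is $2\pi$-periodic in its first argument, and the restriction of $f$ to $B_1$ depends on $s$.*

*Proof.* Choose $R$ as in Section 1.3, uniformly along the branch. By Proposition 1.5, $J_{jm}(ij\nu_*-\alpha,p_*)=0$ for only finitely many $j\ge1$. Let $j_0$ be the largest of them with a non-zero crossing number. Replacing $(\nu_*,m)$ by $(j_0\nu_*,j_0m)$, we may assume that the crossing number is non-zero for $j=1$ and zero for $j\ge2$.

*Step 1: the equation.* Let $\mathcal X^q$ be the space of real functions $g(\theta,|y|)$ in $L^q(\mathbb T\times B_R)$. The operator $\mathcal K_a$ commutes with translations in $s$ and with rotations. Through $\theta=\nu s+m\varphi$, it induces a compact operator $\mathbf K_{p,\nu}:\mathcal X^r\to\mathcal X^q$. On the Fourier mode $e^{ij\theta}$, this operator acts as $K(ij\nu-\alpha)$ in the angular mode $jm$.

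The gain of $\varsigma$ derivatives shows that the Fejér means of $\mathbf K_{p,\nu}$ converge in norm, locally uniformly in $(p,\nu)$. Hence $\mathbf K_{p,\nu}$ is norm continuous in $(p,\nu)$.

We have to solve
$$g=\mathbf K_{p,\nu}\big[N(f_p+g)-N(f_p)\big].\tag{4.1}$$
Since $q>\bar pr$, the right-hand side is $C^1$ in $g$, and it is continuous in $(p,\nu,g)$ together with its derivative. It commutes with translations in $\theta$.

*Step 2: reduction to finite dimension.* Let $\Pi$ be the Riesz projection of $\mathbf K_{p_*,\nu_*}\mathcal V_{p_*}$ for the eigenvalue $1$. It commutes with translations. It vanishes on functions independent of $\theta$, because $J_0(-\alpha)\ne0$. Its range is thus a finite sum $\bigoplus_{j\ge1}E_j$ of finite-dimensional complex spaces, on which translation by $\theta$ acts as $e^{ij\theta}$.

We solve the $(I-\Pi)$ component of (4.1) by the implicit function theorem. What remains is an equivariant equation for $\zeta=\Pi g$:
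$$0=\mathcal G(p,\nu,\zeta)=\bigoplus_jA_j(ij\nu,p)\zeta_j+o(|\zeta|),$$
with a remainder which is uniform in $(p,\nu)$. The matrix $A_j(\lambda,p)$ is the Schur complement of $I-K(\lambda-\alpha)\mathcal V_p$, and it is holomorphic in $\lambda$.

By Proposition 1.5, $A_j$ is singular exactly at the zeros of $J_{jm}(\lambda-\alpha,p)$, with a one-dimensional kernel. The order of vanishing of $\det A_j$ is therefore the order of the pole of $A_j^{-1}$, which is the order of the zero of $J_{jm}$. So $\det A_j$ and $J_{jm}$ have the same crossing number.

By Lemma 3.1, around any small rectangle centred at $(p_*,\nu_*)$, the winding number of $\det A_j(ij\nu,p)$ is non-zero for $j=1$ and zero for $j\ge2$. Lemma A.1 then provides solutions $g_k\ne0$ of (4.1), with $g_k\to0$ and $(p_k,\nu_k)\to(p_*,\nu_*)$.

*Step 3: dependence on $s$.* By compactness, a subsequence of $g_k/\|g_k\|$ converges to a non-zero element of the kernel of $I-\mathbf K_{p_*,\nu_*}\mathcal V_{p_*}$. This element has mean zero in $\theta$ and, by Proposition 1.5, is not identically zero in $B_1$. For large $k$, the function $g_k$ therefore depends on $\theta$ in $B_1$. ∎

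**Lemma 4.2.** *If $f\in L^q_{\rm ul}$ and $f=\mathcal K_aN(f)$, then $(f,\partial_sf)\in C(\mathbb R;H^1\times L^2(B_R))$.*

*Proof.* Inside $\mathcal C_R$, the operator $\mathcal R$ commutes with $\partial_{t,x}$. By Lemma 1.4 and interpolation, $\mathcal K_a$ maps $W^{\mu,r}_{\rm ul}$ into $W^{\mu+\varsigma,q}_{\rm ul}$ for $0\le\mu\le1$. The inequality
$$|N(u)-N(v)|\lesssim(|u|+|v|)^{p-1}|u-v|,$$
applied to differences, shows that $N$ maps $W^{\mu,q}_{\rm ul}$ into $W^{\mu',r}_{\rm ul}$ for $\mu'<\mu\le1$. After finitely many steps, we obtain $f\in W^{1,q}_{\rm ul}$, and then $N(f)\in W^{1,r}_{\rm ul}$.

Let $u=|t|^{-a}f$, and apply Strichartz's estimate to $\partial u=\mathcal R(\partial N(u))$, together with the embedding $\dot H^{1/2}\subset L^{2d/(d-1)}$. By scaling, the part of the source in $Z_j$ contributes $O(e^{(\alpha-1)(k-j)})$ to the norm of $|t|^{a+1}\partial u$ in $C([k,k+1];L^2(B_R))$. The sum over $j\le k$ converges, and the lemma follows. ∎

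### 4.2. Blow-up without a limiting profile

**Theorem 4.3 (Discretely self-similar blow-up).** *Let $\mathcal P_d$ be the set of energy-subcritical exponents $p$ for which there exist $R>1$ and a real solution $u=|t|^{-2/(p-1)}f(s,y)$ of (0.1) in $\mathcal C_R$ such that:*

- *$(f,\partial_sf)$ is continuous and periodic in $s$, with values in $H^1\times L^2(B_R)$;*
- *the restriction of $f(s)$ to $B_1$ is not constant in $s$.*

*Then the following statements hold.*

1. *For every $d\ge2$ and every $\varepsilon>0$, the set $\mathcal P_d$ meets $(p_c,p_c+\varepsilon)$, and the solution can be taken radial.*
2. *The set $\mathcal P_2$ contains a dense subset of $(5,9)$. For these exponents, $f(s,\cdot)$ can be taken to be a fixed non-radial function rotating at constant speed.*

*In both cases there are compactly supported data in $H^1\times L^2$ whose solution blows up at a non-characteristic point, at the ODE rate, and has no limit there in similarity variables, even in the sense of distributions.*

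*Proof.* Point 1 follows from Propositions 3.5 and 4.1 and Lemma 4.2. Point 2 follows in the same way from Proposition 3.8, since $\bar p<9$ is arbitrary.

For the last statement, extend the Cauchy data of $u$ at $t=-1$ from $B_R$ to compactly supported data. The function $u$ has locally finite energy and belongs to $L^{(d+1)(p-1)/2}_{\rm loc}$, which is a uniqueness class for (0.1). By finite speed of propagation, the corresponding solution is equal to $u$ in $\mathcal C_R\cap\{t\ge-1\}$.

The norm $\|\partial_{t,x}u(t)\|_{L^2(|x|<|t|)}$ is the product of $|t|^{\alpha-1/2}$ by a continuous periodic function of $s$ which is not identically zero. The origin is thus a blow-up point, with the ODE rate. It is non-characteristic because $R>1$. Finally, a non-constant periodic function has no limit. ∎

**Remark.**

1. If $s_0$ is a period of $f$, then $u(t,x)=e^{as_0}u(e^{s_0}t,e^{s_0}x)$. This is the usual form of discrete self-similarity.
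2. For $p\in\mathcal P_d$, no functional on $H^1\times L^2(B_1)$ can decrease strictly along all non-stationary solutions. By [2], $\mathcal P_d$ contains no exponent below $p_c$. Hence $\inf\mathcal P_d=p_c$ in every dimension $d\ge2$.

## Concluding remarks

The construction leaves several questions open.

- The exponents are not explicit. We do not prove that $\mathcal P_d$ contains an interval, or a prescribed value such as $p=7$ for $d=2$. This would require information on the direction of the bifurcation.
- Density is proved only for $d=2$ and $p<9$. The bound on $p$ is used in Lemmas 1.4 and 3.6. The dimension is used through the fact that the time average of a rotating solution is radial, so that Proposition 2.4 applies to it.
- The singularities are non-characteristic points of the blow-up surface. We do not claim that they occur at the first blow-up time, nor that they are stable.

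## A. Appendix

### A.1. Proof of Lemma 3.6

Primes now denote $d/d\rho$. The limit problem is covered by reading $T=\eta^2e^{-2\sigma}$ and $\coth\rho=1$, with the axis at $\sigma=-\infty$.

For $\eta\ge\eta_0$, the bounds (3.3) and the inequality $\kappa<2/3$ give
$$|V|+|V'|\lesssim\min(T,T^{3\kappa/2}),\qquad|V''|\lesssim T+T^{4/3},\qquad T'=-2\coth\rho\;T .\tag{A.1}$$
In particular, $U$ is bounded below, and it is positive when $\eta$ is large. As in Lemma 1.3, the zeros with $\operatorname{Re}z>0$ correspond to negative eigenvalues. They are therefore bounded, and absent for large $\eta$.

It remains to consider a zero $z=-\mu+i\nu$ with $0\le\mu\le\alpha<\frac14$ and $\nu\geq0$. Let $\phi$ be the corresponding solution.

*Point 1.* We show that $\nu$ cannot be large. The integer $m\ge\eta_0e^\ell/2$ is large with $n$, and $o(1)$ refers to $\nu,m\to\infty$. Define $\rho_1$ by $T(\rho_1)=\frac34\nu^2$. Then $\coth\rho_1=o(\nu)$.

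On $\rho\ge\rho_1$, let $P=\sqrt{z^2+U}$ be the root which tends to $z$. By (A.1),
$$|P|\approx\nu,\qquad \operatorname{Re}P=-\mu+O\Big(\frac T{\nu^2}\Big),\qquad\Big|\frac{P'}P\Big|\lesssim\frac{|T'|}{\nu^2},\qquad\Big|\Big(\frac{P'}{P^2}\Big)'\Big|=o(1)\frac{|T'|}{\nu^2}.$$
The ratio $\varrho=(P\phi+\phi')/(P\phi-\phi')$ is $O(e^{-2\rho})$ at infinity and satisfies $\varrho'=2P\varrho+\frac{P'}{2P}(1-\varrho^2)$. Therefore
$$\varrho(\rho)+\frac{P'}{4P^2}(\rho)=-\int_\rho^\infty e^{-2\int_\rho^{\rho'}P}\Big[\Big(\frac{P'}{4P^2}\Big)'-\frac{P'}{2P}\varrho^2\Big]d\rho' .$$
The exponential factor is $O(e^{(\rho'-\rho)/2})$, while $T$ decays at least like $e^{-2\rho'}$. It follows that
$$|\varrho(\rho)|\le o(1)+C\sup_{\rho'\ge\rho}|\varrho(\rho')|^2 .$$
A continuity argument from infinity gives $\varrho=o(1)$. Hence
$$\phi'(\rho_1)=-\frac{i\nu}2\,(1+o(1))\,\phi(\rho_1),\qquad \phi(\rho_1)\neq0 .\tag{A.2}$$

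On $\rho\le\rho_1$, we have $-U'\ge\nu^2$ by (A.1). Put
$$F=-\operatorname{Im}(\bar\phi\phi'),\qquad E=|\phi'|^2+(\nu^2-\mu^2-U)|\phi|^2 .$$
Both vanish on the axis, and
$$F'=2\mu\nu|\phi|^2,\qquad E'=4\mu\nu F-U'|\phi|^2 .$$
Thus $F\geq0$ and $E'\ge\nu^2|\phi|^2$. This gives
$$F(\rho_1)\le\frac{2\mu}\nu E(\rho_1)\le \frac{E(\rho_1)}{2\nu}.$$
On the other hand, (A.2) gives
$$F(\rho_1)=\big(\tfrac12+o(1)\big)\nu|\phi(\rho_1)|^2,\qquad E(\rho_1)=\big(\tfrac12+o(1)\big)\nu^2|\phi(\rho_1)|^2 .$$
These relations are incompatible.

*Point 2.* Suppose that zeros exist for a sequence $\eta\to\infty$. By point 1, we may assume that they converge to some $z$. By (3.3), $|V|\lesssim T/\eta^2$. In the variable $\tilde\sigma=\sigma-\log\eta$, the potential $U$ therefore tends to $e^{-2\tilde\sigma}$.

As in the proof of (3.4), the solutions $\phi^-$ and $\phi^+$ converge to non-zero multiples of the modified Bessel functions $K_z(e^{-\tilde\sigma})$ and $I_z(e^{-\tilde\sigma})$. These two functions are independent, which is a contradiction. ∎

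### A.2. A topological lemma

**Lemma A.1.** *Let the circle act on $E=\bigoplus_{j\ge1}E_j\simeq\mathbb C^k$, by $e^{ij\theta}$ on $E_j$. Let $\mathcal D$ be a closed rectangle. Let $\mathcal G(\mu,\zeta)\in E$ be continuous and equivariant for $\mu\in\mathcal D$ and small $\zeta\in E$, with*
$$\mathcal G(\mu,\zeta)=A(\mu)\zeta+o(|\zeta|)$$
*uniformly in $\mu$. Assume that $A=\bigoplus A_j$ is complex linear, continuous, and invertible on $\partial\mathcal D$. Assume also that the winding number of $\det A_j$ along $\partial\mathcal D$ is $m_1\neq0$ for $j=1$, and $0$ for $j\ge2$. Then $\mathcal G$ has zeros with $\zeta\ne0$ arbitrarily small.*

*Proof.* Choose coordinates with weights $j_1=1,j_2,\dots,j_k$. For $Z$ in the unit sphere of $\mathbb C^k$, put
$$\zeta(Z)=\varepsilon(Z_1^{j_1},\dots,Z_k^{j_k}).$$
Both $\zeta(Z)$ and $\mathcal G(\mu,\zeta(Z))$ are sections of the bundle $\mathcal B=\bigoplus_l\mathcal O(j_l)$ over $\mathbb{CP}^{k-1}$. Glue two copies of $\mathcal D\times\mathcal B$ along $\partial\mathcal D$ by means of $A$. This gives a complex vector bundle of rank $k$ over $S^2\times\mathbb{CP}^{k-1}$.

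Suppose that $\mathcal G(\mu,\zeta(Z))$ never vanishes. For small $\varepsilon$, its restriction to $\partial\mathcal D$ is linearly homotopic to $A(\mu)\zeta(Z)$ among sections without zeros. It can then be joined to the section $\zeta(Z)$ of the second copy. The glued bundle has a section without zeros, so its top Chern class vanishes.

However, loops of invertible complex matrices are classified by the winding number of the determinant. The loop $A$ is thus homotopic, block by block, to $\operatorname{diag}(e^{im_1\theta},1,\dots,1)$. Let $\mathsf x$ and $\mathsf y$ be suitably signed generators of $H^2(\mathbb{CP}^{k-1})$ and $H^2(S^2)$. The top Chern class is
$$(\mathsf x+m_1\mathsf y)\prod_{l\ge2}(j_l\mathsf x)=m_1j_2\cdots j_k\;\mathsf x^{k-1}\mathsf y\neq0 .$$
This contradiction proves the lemma. ∎
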